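# Lattice-graded Lie algebras with a compact form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complex $\mathbb Z^n$-graded Lie algebras with finite-dimensional homogeneous components that have a compact real form compatible with the grading. We assume no growth bound, no finite generation, no root decomposition and nothing about the centroid. The graded-simple ones are the loop algebras of finite-dimensional simple Lie algebras, the algebras $\mathfrak{sl}_N$ over unitary quantum tori, and three families with structure constants $\sin\omega(\lambda,\mu)$, $\omega(\lambda,\mu)$ and $\sinh\omega(\lambda,\mu)$.

## 1. Introduction

Throughout, $\Lambda\cong\mathbb Z^n$, and a *graded Lie algebra* is a complex Lie algebra $L=\bigoplus_{\lambda\in\Lambda}L_\lambda$ with $\dim L_\lambda<\infty$ for all $\lambda$.

Allison, Berman, Faulkner and Pianzola [ABFP1] proved that a graded-simple $L$ is a loop algebra of a finite-dimensional simple Lie algebra if and only if it is *fgc*, that is, finitely generated as a module over its centroid. This leaves the classification problem: when is the centroid that large, and which algebras occur when it is not? The main known results are the following.

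* For $n=1$ and polynomial growth, Mathieu [M1] completed the classification begun by Kac [K].
* For all $n$, Iohara and Mathieu [IM] treated the case where $\dim L_\lambda=1$ for every $\lambda$.
* Mathieu [M2] classified the infinite-dimensional simple $\mathbb Z^n$-graded Lie algebras that are strictly Noetherian.
* Centreless Lie tori, which are graded by a finite root system and have one-dimensional root spaces, are either fgc or special linear algebras over quantum tori [BGK, BGKN, Y, N].

Each of these restricts the size of $L$ or imposes root axioms, and every algebra in these lists has $L_0\ne0$. For $n\geq2$ there are many graded-simple algebras with $L_0=0$, where no Cartan subalgebra is available to start from.

We solve the classification problem for all $n$ and arbitrary finite multiplicities, including the case $L_0=0$, under one hypothesis which every multiloop algebra of a finite-dimensional simple Lie algebra satisfies.

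**Definition.** $L$ is *unitary* if it has

* an antilinear involution $*$ with $[x,y]^*=[y^*,x^*]$ and $L_\lambda^*=L_{-\lambda}$, and
* an invariant symmetric bilinear form with $(L_\lambda,L_\mu)=0$ for $\lambda+\mu\neq0$,

such that $\langle x,y\rangle=(x,y^*)$ is a positive definite Hermitian form.

Then $\operatorname{ad}x^*$ is the adjoint of $\operatorname{ad}x$. The real form $\{x:x^*=-x\}$ has an invariant inner product and an action of the compact torus $\operatorname{Hom}(\Lambda,U(1))$ with finite multiplicities.

Let $s$ be one of the functions $\sin$, $\mathrm{id}$, $\sinh$, and let $\omega:\Lambda\times\Lambda\to\mathbb R$ be biadditive and alternating. The formula
$$[e_\lambda,e_\mu]=s(\omega(\lambda,\mu))\,e_{\lambda+\mu}$$
defines a Lie algebra with basis $(e_\lambda)_{\lambda\in\Lambda}$ (cf. [FFZ]). For $s=\mathrm{id}$ it is the Poisson algebra of a torus. Let $\mathfrak s(s,\omega)$ be the span of the noncentral $e_\lambda$.

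**Theorem.** *Let $L$ be graded-simple, with support generating $\Lambda$. Then $L$ is unitary if and only if it is graded-isomorphic to one of the following.*

1. *A loop algebra $\bigoplus_\lambda\mathfrak g_{\pi(\lambda)}\otimes z^\lambda$, where $\mathfrak g$ is finite-dimensional simple and graded by a quotient $\pi:\Lambda\to\bar\Lambda$.*
2. *$\mathfrak{sl}_N(\mathbb C_q)$ with $N\ge2$, where $\mathbb C_q$ is a quantum torus on a sublattice of $\Lambda$, with relations $t_it_j=q_{ij}t_jt_i$ and $|q_{ij}|=1$. The grading is $\deg(t^\lambda E_{ij})=\lambda+d_i-d_j$ for some $d_i\in\Lambda$.*
3. *$\mathfrak s(\sin,\omega)$, $\mathfrak s(\mathrm{id},\omega)$ or $\mathfrak s(\sinh,\omega)$.*

**Corollary A.** *Every unitary graded Lie algebra is the direct sum of its centre and of ideals of types 1–3, each graded by a sublattice.*

**Corollary B.** *A unitary graded-simple Lie algebra has uniformly bounded multiplicities. If $L_0=0$ and $\dim L_\lambda\geq2$ for a single $\lambda$, it is of type 1.*

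**Corollary C.** *A graded-simple $L$ is a loop algebra of a finite-dimensional simple Lie algebra if and only if it is unitary and $\operatorname{ad}y\operatorname{ad}x$ has finitely many eigenvalues for all $\lambda$ and all $x\in L_\lambda$, $y\in L_{-\lambda}$.*

Corollary C is a realization theorem that does not mention the centroid. The case $L_0=0$ of the Theorem is the Lie analogue of the classification of ergodic torus actions on von Neumann algebras [OPT]. Algebras of Witt type are not unitary, so the Theorem does not contain [M1] or [IM], and the problem without unitarity remains open.

**Method.** If $L_0\ne0$, we reduce to the known theory of Lie tori (§3). The new work is the case $L_0=0$ (§§4–6). There each rational line in $\Lambda$ supports an abelian subalgebra. We show that either the line carries an element of the centroid, or all roots of this subalgebra are chords of a single circle.

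Decomposing under a rank-one subalgebra and ending with a partially defined cocycle follows the strategy of [IM]. The expansion in Lemma 4 is modelled on the $\Gamma$-conformal algebras of [GK]. One step in Lemma 6 is a version of Dong's lemma.

## 2. Preliminaries

We use four known facts.

**(F1)** A graded-simple $L$ is of type 1 if and only if it is fgc. It is fgc if the support of its centroid has finite index in $\Lambda$. See [ABFP1, Lemmas 4.3.4 and 4.3.8, Proposition 4.4.5, Theorem 7.1.1].

**(F2)** A complex centreless Lie torus, graded by a lattice, that is not fgc is isomorphic to some $\mathfrak{sl}_N(\mathbb C_q)=[\mathfrak{gl}_N(\mathbb C_q),\mathfrak{gl}_N(\mathbb C_q)]$, $N\geq2$, with its standard root grading and lattice grading. See [N, BGK, BGKN, Y] and the summary in the introduction of [ABFP2].

**(F3)** Let $R$ be a set of nonzero vectors in a real inner product space, closed under the reflections in its elements, with all $2(\alpha|\beta)/(\alpha|\alpha)\in\mathbb Z$. If $R$ has finite rank, it is a finite root system. If $R$ is irreducible of infinite rank, it has type $A_I$, $B_I$, $C_I$, $D_I$ or $BC_I$ with respect to orthogonal vectors $v_a$ ($a\in I$) of equal length. Here $A_I=\{v_a-v_b:a\ne b\}$, and the other types contain all $\pm v_a\pm v_b$ with $a\ne b$. Each automorphism is induced by a unique signed permutation of the $v_a$, and in type $A_I$ all its signs are equal. See [LN, §§4, 8, 9].

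**(F4)** An $\mathfrak{sl}_2$-weight module with finite-dimensional weight spaces and an inner product for which $e^*=f$ is a sum of finite-dimensional modules. Indeed, the Casimir operator $h^2/2+ef+fe\ge h^2/2$ is diagonalizable, and it bounds the weights on each of its eigenspaces.

An *exponential polynomial* on a lattice is a finite sum of products of a polynomial and a character. Its *polynomial part* is the coefficient of the trivial character. A function is an exponential polynomial if and only if, for each vector of some basis, it is killed by a nonzero polynomial in the corresponding shift.

**The listed algebras are unitary.** In type 1, the compact group $\operatorname{Hom}(\bar\Lambda,U(1))$ acts on $\mathfrak g$ and so preserves a compact real form. Use the corresponding involution and the Killing form, together with $(z^\lambda)^*=z^{-\lambda}$ and the constant term. In type 2, use $t_i^*=t_i^{-1}$, the conjugate transpose and the constant term of the trace. In type 3, use $e_\lambda^*=-e_{-\lambda}$ and $(e_\lambda,e_{-\lambda})=-1$.

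We also note that $\mathfrak s(s,\omega)$ is a subalgebra, since $\omega(\lambda,\mu)=\omega(\lambda+\mu,\mu)$. If nonzero, it is graded-simple. Indeed, the ideal generated by $e_\lambda$ contains $e_\mu$ whenever $s(\omega(\lambda,\mu))\ne0$, and $\Lambda$ is not a union of two proper subgroups.

In §§3–6, $L$ is unitary and graded-simple, and its support generates $\Lambda$.

## 3. The case $L_0\ne0$

The algebra $L_0$ is the complexification of a compact Lie algebra. Choose a $*$-stable Cartan subalgebra $H\subset L_0$, and decompose $L=\bigoplus L_\lambda^\alpha$ into $H$-weight spaces. The weights lie in the dual of the Euclidean space $\{h\in H:h^*=h\}$. The set $\Delta$ of nonzero weights is nonempty, because $L$ is centreless. By invariance,
$$[x,y]=(x,y)h_\alpha\qquad(x\in L^\alpha_\lambda,\ y\in L^{-\alpha}_{-\lambda}),$$
where $h_\alpha\in H$ represents $\alpha$.

For $\alpha\in\Delta$ and $0\neq x\in L_\lambda^\alpha$, the elements $x,x^*$ therefore generate a copy of $\mathfrak{sl}_2$, and (F4) applies to each $\bigoplus_jL^{\beta+j\alpha}_{\mu+j\lambda}$. By (F3), $\Delta$ is a finite root system. The weight spaces of any one irreducible component generate a graded ideal that commutes with the weight spaces of the other components. Hence $\Delta$ is irreducible and its weight spaces generate $L$. Also $\dim L^\alpha_\lambda=1$, since a nonzero $x'\in L_\lambda^\alpha$ orthogonal to $x$ would be a lowest weight vector of positive weight.

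Choose simple roots $\alpha_i$ and degrees $\lambda_i$ with $L_{\lambda_i}^{\alpha_i}\ne0$. Let $\varphi$ be the additive map with $\varphi(\alpha_i)=\lambda_i$, and give $L^\alpha_\lambda$ the new degree $\lambda-\varphi(\alpha)$. Applying simple reflections shows that every indivisible root occurs in new degree $0$. We have now verified the axioms of a centreless Lie torus [ABFP2, Definition 1.1.6], for the sublattice generated by the new degrees.

By (F1) and (F2), either $L$ is of type 1, or $L=\mathfrak{sl}_N(\mathbb C_q)$ graded as in type 2. In the second case the $\mathfrak{sl}_2$-weights above lie in $[-2,2]$. So each homogeneous root vector acts on $L$ as a bounded operator, and hence so does every element of $L$. If $q_{ij}$ is not a root of unity, then $L$ contains $t_i^{\pm1}E_{11}$ and $t_j^kE_{11}$ for $k\ne0$, and
$$[t_i^{-1}E_{11},[t_iE_{11},t_j^kE_{11}]]=(2-q_{ij}^k-q_{ij}^{-k})\,t_j^kE_{11}.\tag{1}$$
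Boundedness forces $|q_{ij}|=1$. Thus $L$ is of type 2.

## 4. The case $L_0=0$: roots along a line

Assume $L_0=0$ until the end of §6. For homogeneous $x$ we have $[x,x^*]=0$, so
$$\|[x,v]\|=\|[x^*,v]\|\qquad(v\in L).\tag{2}$$

**Lemma 1.** *For every $\lambda$, the algebra $\bigoplus_kL_{k\lambda}$ is abelian.*

*Proof.* We show $[L_{a\lambda},L_{b\lambda}]=0$ by induction on $|a|+|b|$. By (2) we may assume $a\ge b>0$. For $x\in L_{a\lambda}$ and $y\in L_{b\lambda}$,
$$\|[y,x]\|^2=\|[y^*,x]\|^2=\langle x,[y,[y^*,x]]\rangle=0,$$
because $[y^*,x]\in L_{(a-b)\lambda}$. ∎

Fix a primitive $\nu\in\Lambda$ with $A=\bigoplus_kL_{k\nu}\ne0$. Let $Z$ be the centralizer of $A$, and let $N=Z^\perp=[A,L]\neq0$. Both are graded and $*$-stable, and $[Z,N]\subset N$. Hence $N+[N,N]$ is a graded ideal, so it equals $L$.

### Fields and chains

For a linear functional $\alpha$ on $A$, write $\alpha_k$ for its restriction to $L_{k\nu}$. Call $\alpha$ *real* if $\alpha(x^*)=\overline{\alpha(x)}$. For $t\in\mathbb C^\times$, define the *twist* $\alpha^t$ by $(\alpha^t)_k=t^k\alpha_k$. A twist with $|t|=1$ is a *rotation*, and rotations preserve reality. Real functionals satisfy $\|\alpha_k\|=\|\alpha_{-k}\|$. Therefore, for nonzero real $\alpha,\beta$,
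$$\alpha^t=r\beta\quad\Longrightarrow\quad |t|=1,\ r\in\mathbb R.\tag{3}$$

A *field of weight $\alpha$* is a sequence $F_j\in L_{\mu+j\nu}$ ($j\in\mathbb Z$, $\mu$ fixed) such that
$$[x,F_j]=\alpha(x)F_{j+k}\qquad(x\in L_{k\nu}).$$
For real $\alpha\neq0$, put $m_\alpha=\gcd\{k:\alpha_k\ne0\}$. A *chain* is a field $y$ of such a weight in which $y_j$ is a unit vector for $j\in m_\alpha\mathbb Z$ and zero otherwise. The weights of chains are the *roots*, and $R$ is the set of roots. It is stable under rotations and negation: $(t^{-j}y_j)$ has weight $\alpha^t$, and $y^\dagger_j=(y_{-j})^*$ has weight $-\alpha$.

The space $N$ is an orthogonal direct sum of spans of chains. To see this, take a nonzero graded $A$-submodule of $N$. The degree-zero part of $U(A)$ acts on it by commuting normal operators, so it has a homogeneous joint unit eigenvector $y_0$. On $U(A)y_0$, each nonzero homogeneous operator $b$ from $U(A)$ has $b^*b$ equal to a positive scalar. So $U(A)$ acts through $\mathbb C[\tau^{\pm1}]$ with $\tau$ homogeneous and unitary, and the $\tau^jy_0$ form a chain. Now pass to the orthogonal complement.

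We fix such a decomposition. Projecting onto it and using (3) shows that a nonzero real weight of a nonzero field is a root.

If $F,F'$ have the same degrees and the same nonzero real weight, then $\langle F_j,F'_j\rangle$ is periodic in $j$. Its mean $\langle\!\langle F,F'\rangle\!\rangle$ is an inner product on the finite-dimensional space of such fields.

Define $h_k^\alpha\in L_{k\nu}$ by $\langle x,h^\alpha_k\rangle=\alpha_k(x)$, and put
$$B_k(\alpha,\beta)=\beta(h_k^\alpha)=\langle h^\alpha_k,h_k^\beta\rangle.$$
For a chain $y$ with root $\alpha$, invariance gives
$$[y_i,y_j^*]=h^\alpha_{i-j}\qquad(i,j\in m_\alpha\mathbb Z).\tag{4}$$

**Lemma 2.** *Let $\alpha$ be a root and $m=m_\alpha$. There are $s\in\{\sin,\mathrm{id},\sinh\}$ and $\kappa,\theta>0$, with $s(\theta)\ne0$, such that $\|\alpha_{km}\|=\kappa|s(k\theta)|$ for all $k$.*

We call $\alpha$ *elliptic*, *parabolic* or *hyperbolic* accordingly.

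*Proof.* Divide all indices by $m$, and put $b_k=\|h^\alpha_k\|^2$. Then $b_0=0$, $b_{-k}=b_k$ and $[h^\alpha_k,y_i]=b_ky_{i+k}$. By (4) and the Jacobi identity,
$$\langle[y_i,y_j],[y_{i'},y_{j'}]\rangle=b_{j-i'}-b_{i-i'}\qquad(i+j=i'+j').\tag{5}$$
If $b_1=0$, then $[y_0,y_1]=0$, and pairing with $[y_{-k},y_{k+1}]$ gives $b_{k+1}=b_k$ for all $k$. This is impossible, so $b_1>0$.

Let $\lambda=\deg y_0$, $e=\operatorname{ad}y_0$ and $f=\operatorname{ad}y_0^*$. Then $feh_1^\alpha=b_1h_1^\alpha$. By Lemma 1, the operators $e$, $f$ and $\operatorname{ad}[y_1,y_{-1}]$ commute. So $v=[[y_1,y_{-1}],h_1^\alpha]$ satisfies $v=b_1^{-2}e^2f^2v$. Since $f^2v\in L_{m\nu}$ and $eL_{m\nu}=\mathbb Cy_1$, we get $v\in\mathbb C[y_0,y_1]$.

On the other hand, $v=b_1([y_{-1},y_2]+[y_0,y_1])$. Hence $[y_{-1},y_2]=\tau[y_0,y_1]$ for a scalar $\tau$. Pairing with $[y_{-k},y_{k+1}]$ and using (5),
$$b_{k+2}-b_{k-1}=\tau(b_{k+1}-b_k).$$
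Taking $k=0$ gives $1+\tau=b_2/b_1\ge0$. Write $1+\tau$ as $4\cos^2\theta$ with $0<\theta\le\pi/2$, as $4$, or as $4\cosh^2\theta$ with $\theta>0$. The recurrence then gives $b_k=b_1s(k\theta)^2/s(\theta)^2$, with $s=\sin,\mathrm{id},\sinh$ respectively. ∎

### Circles and chords

Write $\mathbf i=\sqrt{-1}$. A *circle* is a pair $(s,\varepsilon)$, where $\varepsilon$ is a real functional such that, for some $m\geq1$ and $\kappa>0$, we have $\|\varepsilon_k\|=\kappa$ for $k\in m\mathbb Z\setminus\{0\}$ and $\varepsilon_k=0$ otherwise. Put $\Theta=\mathbb R/\pi\mathbb Z$ if $s=\sin$, and $\Theta=\mathbb R$ otherwise.

A *chord of angle $\theta\in\Theta\setminus\{0\}$* is a rotation of the functional supported on $m\mathbb Z$ with components $\mathbf i\,s(k\theta)\varepsilon_{km}$. Its negative is a chord of angle $-\theta$.

**Lemma 3.** *Suppose $\alpha^a+\beta^b=\gamma$, where $\alpha,\beta,\gamma$ are roots and $(|a|,|b|)\ne(1,1)$. Then $\alpha,\beta,\gamma$ are chords of one circle $(\sinh,\varepsilon)$.*

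*Proof.* For suitable rotations $\alpha^{(1)},\alpha^{(2)},\alpha^{(3)}$ of $\alpha,\beta,-\gamma$, we have $\sum_le^{c_lk}\alpha_k^{(l)}=0$ for all $k$. Here the $c_l$ are real and not all equal. By reality, also $\sum_le^{-c_lk}\alpha^{(l)}_k=0$. Solving these two equations gives a real functional $\varepsilon$ with
$$\alpha_k^{(l)}=\mathbf i\sinh(d_lk)\,\varepsilon_k,\qquad(d_1,d_2,d_3)=(c_2-c_3,\ c_3-c_1,\ c_1-c_2).$$
All $d_l$ are nonzero, so the three roots have the same $m$. It remains to show that $\|\varepsilon_{km}\|$ is constant for $k>0$.

Since $\sum d_l=0$, two of the numbers $m|d_l|$ differ, say $d<d'$. Lemma 2 for the corresponding roots gives
$$\kappa|s(k\theta)|\sinh(d'k)=\kappa'|s'(k\theta')|\sinh(dk)\qquad(k>0).$$
As $s(k\theta)$ does not tend to $0$, we must have $s'=\sinh$. Then $|s(k\theta)|\sim Ce^{ck}$ for some $C>0$ and real $c$, which forces $s=\sinh$. The leading terms give $\kappa=\kappa'$ and $\theta+d'=\theta'+d$. The product formula for $\sinh$ then gives $|\theta-d'|=|\theta'-d|$. Thus $\{\theta,d'\}=\{\theta',d\}$, so $\theta=d$ and $\|\varepsilon_{km}\|=\kappa$. ∎

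### Brackets of fields

**Lemma 4.** *Let $y$ be a chain with root $\alpha$, and let $F$ be a field of weight $\beta\in R$. There is a finite expansion*
$$[y_i,F_j]=\sum_{t\in\mathbb C^\times}t^i\big(G^t_{i+j}+(r_ti-j)U^t_{i+j}\big),\tag{6}$$
*where $G^t,U^t$ are fields of weight $\alpha^t+\beta$, with the following properties.*

* *If $t$ occurs, then $\alpha^t+\beta$ is zero or a twist of a root.*
* *$U^t=0$ unless $|t|=1$ and $\beta=r_t\alpha^t$ with $r_t\in\mathbb R\setminus\{0,-1\}$.*

By (3), if $t$ occurs and $|t|=1$, then $\alpha^t+\beta\in R\cup\{0\}$. If $t$ occurs and $|t|\ne1$, then Lemma 3 applies to $\alpha$ and $\beta$.

*Proof.* Let $w$ be a chain of our decomposition, with root $\gamma$, reindexed so that $w_{i+j}$ has the degree of $[y_i,F_j]$. Put $c(i,j)=\langle[y_i,F_j],w_{i+j}\rangle$. By invariance, $c$ is killed by the operators
$$\alpha(x)X^k+\beta(x)Y^k-\gamma(x)\qquad(x\in L_{k\nu}),$$
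where $X,Y$ are the shifts in $i,j$. Their common zeros in $(\mathbb C^\times)^2$ are the pairs $(a,b)$ with $\alpha^a+\beta^b=\gamma$.

In logarithmic coordinates, the tangent space at such a zero is $\{(\xi,\eta):\xi\alpha^a+\eta\beta^b=0\}$. So the zero is isolated and reduced if $\alpha^a$ and $\beta^b$ are linearly independent.

Otherwise $\alpha^a=p\gamma$ and $\beta^b=p'\gamma$ with $p+p'=1$. By (3), $|a|=|b|=1$ and $p,p'$ are real and nonzero. Choose $k$ with $\gamma_k\ne0$, and use local coordinates $X'=(X/a)^k$, $Y'=(Y/b)^k$. The equations include $pX'+p'Y'=1$ and $p/X'+p'/Y'=1$. Multiplying them gives $(X'-Y')^2=0$, so the zero has multiplicity at most two. The corresponding solutions are $a^ib^j$ and $a^ib^j(ri-j)$ with $r=p'/p\ne-1$, as one checks directly.

Thus $c$ is a finite linear combination of these functions. Now $a^ib^jw_{i+j}=t^i\,b^{i+j}w_{i+j}$ with $t=a/b$, and the field $(b^lw_l)$ has weight $\alpha^t+\beta$. So the component along $w$ has the required form.

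Only finitely many $w$ contribute. Indeed, if $m_\gamma>m=m_\alpha$, then $a^m\alpha_m+b^m\beta_m=0$, and $\alpha_m\ne0$ by Lemma 2. This leaves finitely many values of $a/b$, each of which determines $m_\gamma$. So $m_\gamma$ is bounded. Since the $L_\mu$ are finite-dimensional, a coset of $\mathbb Z\nu$ carries only finitely many orthogonal chains with bounded $m_\gamma$.

Finally, fix $l$ and let $z(i)$ be the $Z$-component of $[y_i,F_{l-i}]$. It satisfies $\alpha(x)z(i+k)+\beta(x)z(i)=0$ for $x\in L_{k\nu}$. Hence $z(i)=\sum t^iG_l^t$ with $G^t_l\in Z$, summed over the finitely many $t$ with $\alpha^t+\beta=0$. ∎

**Lemma 5.** *Let $R'\subset R$ be nonempty and stable under rotations and negation. Suppose that $\beta\in R'$ whenever $\alpha^a+\beta^b+\gamma=0$ with $\alpha\in R'$ and $\beta,\gamma\in R$. Then $R'=R$.*

*Proof.* Write $N=N'\oplus N''$ according to whether the root of a chain lies in $R'$. Lemma 4 gives $[N',N'']=0$. Also $[Z,N']\subset N'$, since $Z$ commutes with $A$. So the subalgebra generated by $N'$ is a nonzero graded ideal, and it equals $L$. Then $N''$ is central, hence zero. ∎

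Write $eF=G^1$ for the field in (6), and $fF$ for the corresponding field when $y$ is replaced by $y^\dagger$. Both depend linearly on $F$.

**Lemma 6.** *Let $y$ and $z$ be chains with roots $\alpha$ and $\beta$, and let $F$ be a field of weight $\beta$.*

(a) *$B_k(\alpha,\beta)$ is an exponential polynomial in $k$. It vanishes if $y$ and $z$ commute. It is bounded if, in the expansions of $[y_i,z_j]$ and $[y_i^\dagger,z_j]$, all $t$ have modulus one and all $U^t$ vanish.*

(b) *If some $U^t$ in (6) is nonzero, then $\alpha$ is parabolic.*

(c) *If $\alpha$ is not parabolic and $\beta\ne\pm\alpha$, then the polynomial part $p$ of $B_k(\alpha,\beta)$ is a constant, and*
$$\langle\!\langle fF,fF\rangle\!\rangle-\langle\!\langle eF,eF\rangle\!\rangle=p\,\langle\!\langle y,y\rangle\!\rangle\langle\!\langle F,F\rangle\!\rangle.$$

*Proof.* On the rank-three lattice $\{i+j=i'+j'\}$, put
$$\Phi_+=\langle[y_i,F_j],[y_{i'},F_{j'}]\rangle,\qquad\Phi_-=\langle[y_{i'}^*,F_j],[y_i^*,F_{j'}]\rangle.$$
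The Jacobi identity and (4) give
$$\Phi_--\Phi_+=B_{i-i'}(\alpha,\beta)\,\|y_i\|^2\|F_{j'}\|^2.\tag{7}$$

(a) Let $M=\operatorname{lcm}(m_\alpha,m_\beta)$, so that $B_k=0$ unless $M\mid k$. In (7), take $F=z$, $i=j'=Ml+d$ and $i'=j=-Ml$, with $d\in\{0,M\}$. This expresses $B_{2Ml+d}$ through four brackets whose degrees do not depend on $l$. The claims follow from (6) and (2).

(b), (c) By (6), $\Phi_+$ is killed by nonzero polynomials in each of the shifts $(i,j)\mapsto(i+1,j-1)$ and $(i',j')\mapsto(i'+1,j'-1)$. Likewise, $\Phi_-$ is killed by a nonzero polynomial in the shift $(i,j')\mapsto(i+1,j'+1)$. These three shifts form a basis of the lattice. By (7) and (a), both $\Phi_+$ and $\Phi_-$ are therefore exponential polynomials.

Take polynomial parts in (7). The right side gives $p(i-i')\langle\!\langle y,y\rangle\!\rangle\langle\!\langle F,F\rangle\!\rangle$. On the left, only the terms with $t=1$ in the expansions contribute, and the periodic inner products of fields of nonzero weight are replaced by their means. If $\beta\ne\pm\alpha$ and the fields $U$ vanish, this is the identity in (c). So it remains to prove (b).

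After rotating $y$, assume $u=\langle\!\langle U^1,U^1\rangle\!\rangle>0$. Then $\beta=r\alpha$ with $r\ne0,-1$. Put $k=i-i'$ and $S=\frac12(ri-j+ri'-j')$. These are independent linear forms. The quadratic term of the polynomial part of $\Phi_+$ is
$$u(ri-j)(ri'-j')=u\big(S^2-(r+1)^2k^2/4\big).$$
That of $\Phi_-$ is, for some constant $C$,
$$C(ri'-j)(ri-j')=C\big(S^2-(r-1)^2k^2/4\big).$$
This includes the case $r=1$, where the relevant field has weight zero and the polynomial part of $\Phi_-$ is a polynomial in $j-i'=-S$.

The difference depends only on $k$. So $C=u$, and the difference is $urk^2\ne0$. Thus $B_k(\alpha,\beta)=r\|\alpha_k\|^2$ has nonconstant polynomial part, and $\alpha$ is parabolic by Lemma 2. ∎

## 5. A centroid or a circle

**Proposition 7.** *One of the following holds.*

(A) *The centroid of $L$ contains an invertible element of degree $M\nu$, for some $M>0$.*

(B) *All roots are chords of one circle $(s,\varepsilon)$. If $s=\sin$, infinitely many angles occur.*

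The proof occupies §§5.1–5.4.

### 5.1. Some root is not elliptic

By Lemma 2, such a root is a chord of a circle $(s,\varepsilon)$ with $s\in\{\mathrm{id},\sinh\}$. Let $R'$ be the set of roots that are chords of this circle. We check the hypothesis of Lemma 5. Let $\alpha\in R'$.

If $\alpha$ and a root $\beta$ are chords of some circle $(\sinh,\varepsilon')$, then $\beta\in R'$. Indeed, comparing the two formulas for $\|\alpha_k\|$ shows that $s=\sinh$ and that the two angles of $\alpha$ agree up to sign. So $\varepsilon'$ is a rotation of $\pm\varepsilon$.

Next, if $B_k(\alpha,\beta)$ is unbounded, then $\beta\in R'$. Indeed, by Lemma 6(a), one of the two expansions has a term with $|t|\ne1$ or with $U^t\ne0$. In the first case, apply Lemma 3 and the previous paragraph. In the second, $s=\mathrm{id}$ by Lemma 6(b), and $\beta$ is a real multiple of a rotation of $\alpha$.

Now suppose $\alpha^a+\beta^b+\gamma=0$. If $(|a|,|b|)\ne(1,1)$, then $\beta\in R'$ by Lemma 3. Otherwise, after rotating, $\alpha+\beta+\gamma=0$. Since
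$$B_k(\alpha,\beta)+B_k(\alpha,\gamma)=-\|\alpha_k\|^2$$
is unbounded, one of $\beta,\gamma$ lies in $R'$. The other, say $\delta$, then has $\delta_k\in\mathbb C\varepsilon_k$ for all $k$. So $|B_k(\alpha,\delta)|=\|\alpha_k\|\|\delta_k\|$, which is unbounded by Lemma 2. Hence $\delta\in R'$ too.

Lemma 5 gives $R'=R$, which is (B).

### 5.2. All roots are elliptic

By Lemmas 3 and 6(b), in every expansion (6) all $t$ have modulus one and all $U^t$ vanish. So each $B_k(\alpha,\beta)$ is a trigonometric polynomial in $k$. Let $(\alpha|\beta)$ be its mean. This number is real, since $B_{-k}=\overline{B_k}$. A nonnegative trigonometric polynomial with mean zero vanishes, so $(\cdot|\cdot)$ is an inner product on the real span of $R$. It is invariant under rotations, and
$$B_k(\alpha,\beta)=\sum_{|t|=1}(\alpha|\beta^t)\,t^{-k}.\tag{8}$$
Comparing this with Lemma 2, we find that for every root $\alpha$,
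$$(\alpha|\alpha^t)=0\ \text{ for almost all }t,\qquad(\alpha|\alpha^t)\le0\ \text{ if }\alpha^t\ne\alpha,\qquad\sum_t(\alpha|\alpha^t)=0.\tag{9}$$

We claim that $R$ satisfies the hypotheses of (F3). Let $\alpha,\beta\in R$. If $\beta\in\mathbb Z\alpha$, integrality and closure under the reflection in $\alpha$ are clear. Otherwise, choose chains $y,z$ with roots $\alpha,\beta$, and put $\lambda=\deg y_0$ and $\mu=\deg z_0$. Let $V_l$ be the space of fields of weight $\beta+l\alpha$ with $F_j\in L_{\mu+l\lambda+j\nu}$.

The operators $e:V_l\to V_{l+1}$ and $f:V_{l+1}\to V_l$ are adjoint, as one sees by taking constant terms in
$$\langle[y_i,F_j],G_{i+j}\rangle=\langle F_j,[y_i^*,G_{i+j}]\rangle.$$
By Lemma 6(c), $[e,f]$ acts on $V_l$ as the scalar $\langle\!\langle y,y\rangle\!\rangle(\alpha|\beta+l\alpha)$. After rescaling $e$ and $f$, (F4) applies to $\bigoplus_lV_l$. It shows that $l_0=2(\alpha|\beta)/(\alpha|\alpha)$ is an integer and that $V_{-l_0}\ne0$. This proves the claim.

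Let $R_0$ be an irreducible component of $R$. Three roots with sum zero lie in one component. So by Lemma 5, every root is a rotation of a root in $R_0$. Let $\Gamma\subset U(1)$ be the stabilizer of $R_0$.

### 5.3. $\Gamma$ is infinite

By (9), a $\Gamma$-orbit in $R_0$ contains infinitely many mutually orthogonal roots. So $R_0$ has infinite rank, and $\Gamma$ acts by signed permutations on the vectors $v_a$ of (F3).

The stabilizer $\Gamma_a$ of $v_a$ is finite. Indeed, for $\alpha=v_a-v_b$ and $g\in\Gamma_a$, we have $(\alpha|\alpha^g)\ne0$ unless $v_b^g=-v_b$. The exceptional $g$, if any, form a nontrivial coset of a subgroup of $\Gamma_a$. If $\Gamma_a$ were infinite, infinitely many $g$ would remain, contradicting (9).

Hence for almost all $g\in\Gamma$ the vectors $v_a,v_a^g,v_a^{g^2}$ are pairwise orthogonal. For such $g$, the vector $\alpha=v_a+v_a^g$ has $\alpha^g\ne\alpha$ and $(\alpha|\alpha^g)>0$. By (9), it is not a root. This excludes the types $B,C,D,BC$. In type $A$ it excludes elements acting with sign $-1$, since these would form an infinite coset.

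So $R_0=A_I$ and $\Gamma$ permutes the $v_a$. This action is transitive, since otherwise $\sum_t(\alpha|\alpha^t)>0$ for $\alpha=v_a-v_b$ with $a,b$ in different orbits.

Fix $a$, and put $m=|\Gamma_a|$ and $\xi(g)=v_a^g-v_a\in R_0\cup\{0\}$. From $\xi(gg')=\xi(g')^g+\xi(g)$ and commutativity we get
$$(g^k-1)\,\xi(g')_k=(g'^k-1)\,\xi(g)_k.$$
As $\Gamma$ is infinite, there is a real functional $\varepsilon$ with $\xi(g)_k=(g^k-1)\varepsilon_k$ for all $g$ and $k$. By (8),
$$\|\xi(g)_k\|^2=(v_a|v_a)\,|g^k-1|^2\sum_{\zeta^m=1}\zeta^k.$$
So $(\sin,2\varepsilon)$ is a circle. For $g\notin\Gamma_a$, the root $\xi(g)$ is a chord of it, with angle $\theta$ given by $e^{2\mathbf i\theta}=g^m$. Every root is a rotation of some $\xi(g)$. This is (B).

### 5.4. $\Gamma$ is finite

Let $M=|\Gamma|$. Rotate each chain of our decomposition so that its root lies in $R_0$. Each $m_\alpha$ divides $M$, because the $m_\alpha$-th roots of unity fix $\alpha$. Define a unitary operator $c$ on $N$ by $cy_j=y_{j+M}$ on these chains.

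If one root of $R_0$ is the rotation of another by $t$, then $t^M=1$. Hence $cF_j=F_{j+M}$ for every field $F$ with weight in $R_0$. Applying this to $y^\dagger$ gives
$$(cu)^*=c^{-1}u^*,\qquad\text{and so}\qquad(cu,v)=(u,cv)\qquad(u,v\in N).$$
If $\alpha,\beta\in R_0$ and $t$ occurs in (6), then $\alpha^t+\beta\in R\cup\{0\}$. So $t\in\Gamma$ and $\alpha^t+\beta\in R_0\cup\{0\}$. With subscripts denoting components in $L=N\oplus Z$, it follows that
$$[cu,v]=[u,cv],\qquad[cu,v]_N=c\big([u,v]_N\big)\qquad(u,v\in N).\tag{10}$$

We extend $c$ to $Z$. Let $u,v,w,w'\in N$ be homogeneous, and put
$$\phi_1(d)=\big([c^{-d}u,v],[c^dw,w']\big).$$
Apply the Jacobi identity to $c^au,c^bv,c^dw$ with $a+b+d=0$, and pair with $w'$. By (10), the result has the form $\phi_1(d)+\phi_2(a)+\phi_3(b)=0$. So $\phi_1$ is an affine function of $d$. By (10) and (2),
$$\|[c^{2d}u,v]\|=\|[c^du,c^dv]\|=\|[c^{-d}u^*,c^dv]\|=\|[u^*,v]\|.$$
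The same holds for $w,w'$. So $\phi_1$ is bounded on the even integers, and is therefore constant. This gives
$$([cu,v],[w,w'])=([u,v],[cw,w']).$$
The same identity holds for the $N$-components by (10), hence also for the $Z$-components.

Since $Z=[N,N]_Z$ and the form is nondegenerate on $Z$, the rule $c([u,v]_Z)=[cu,v]_Z$ defines a symmetric operator on $Z$. Now $c$ is symmetric on $L$, and $c[u,v]=[u,cv]$ for $u,v\in N$. For $z\in Z$,
$$(c[u,z],v)=-(z,[u,cv])=-(cz,[u,v])=([u,cz],v).$$
Both $c[u,z]$ and $[u,cz]$ lie in $N$, so they are equal. Thus $c$ commutes with $\operatorname{ad}N$, and $N$ generates $L$. So $c$ is a nonzero element of the centroid of degree $M\nu$. It is invertible by graded simplicity. This is (A), and Proposition 7 is proved. ∎

### 5.5. The angle is additive

Let $a(\lambda,\mu)=a(\mu,\lambda)$ be the Hilbert–Schmidt norm of the bracket $L_\lambda\otimes L_\mu\to L_{\lambda+\mu}$.

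**Proposition 8.** *In case* (B), *let $m,\kappa$ be the constants of the circle, and put $\nu_0=m\nu$. Then $\dim L_{k\nu}=1$ for $k\in m\mathbb Z\setminus\{0\}$, and $L_{k\nu}=0$ otherwise. There is a homomorphism $\theta:\Lambda\to\Theta$ with infinite image such that $\theta(\nu_0)=0$ and*
$$a(k\nu_0,\mu)=\kappa\,|s(k\theta(\mu))|\qquad(k\in\mathbb Z,\ \mu\in\Lambda).\tag{11}$$

*Proof.* A homogeneous element of $A$ killed by $\varepsilon$ is central, hence zero. This gives the dimensions.

If twists of chords sum to zero, then their angles sum to zero. For $s=\sin$ or $\sinh$, a twisted chord has components $C(P^k-Q^k)\varepsilon_{km}$, where $C$ depends only on $s$, and $P/Q$ is $e^{2\mathbf i\theta}$ or $e^{2\theta}$ respectively. By independence of characters, the multisets of $P$'s and $Q$'s coincide, and we take their products. For $s=\mathrm{id}$, the relation reads $\sum_l\theta_lP_l^k=0$ for all $k\ne0$, and so it holds for $k=0$ as well. In particular, the angle of a chord is well defined.

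Any two roots have $B_m(\alpha,\beta)\ne0$. So by Lemma 6(a), no two chains commute. Each chain occupies a coset of $\mathbb Z\nu_0$. Two orthogonal chains $y,z$ in the same coset would have $[y_i^*,z_j]\in A\cap A^\perp=0$, and would commute by (2). So each coset carries at most one chain of our decomposition.

Let $\Sigma\subset(\Lambda/\mathbb Z\nu_0)\times\Theta$ be the set of pairs (coset, angle) of these chains. Then $\Sigma=-\Sigma$. By Lemma 4 and the last two paragraphs, the sum of two elements of $\Sigma$ lies in $\Sigma$ whenever its angle is nonzero. In particular, infinitely many angles occur also when $\Theta=\mathbb R$.

Let $G$ be the group generated by $\Sigma$. Every $g=\sigma_1+\dots+\sigma_l\in G$ (with $\sigma_i\in\Sigma$) of nonzero angle lies in $\Sigma$. To see this, choose $\sigma\in\Sigma$ so that all $\sigma+\sigma_1+\dots+\sigma_i$ have nonzero angle. Then $\sigma+g\in\Sigma$, and so $g=(\sigma+g)-\sigma\in\Sigma$.

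The projection $G\to\Lambda/\mathbb Z\nu_0$ is surjective, because $N$ generates $L$. It is injective, because for $g$ in its kernel we can choose $\sigma$ with $\sigma,\sigma+g\in\Sigma$, and each coset carries at most one chain. So $G$ is the graph of a homomorphism $\theta$. The space $N_\mu$ is one-dimensional if $\theta(\mu)\ne0$ and zero otherwise, and (11) follows. ∎

## 6. Reconstruction of the algebra

Suppose (A) holds for every primitive $\nu$ with $A\ne0$. Then the support of the centroid contains a nonzero multiple of every element of the support of $L$. So it has finite index in $\Lambda$, and $L$ is of type 1 by (F1).

Otherwise, fix $\nu_0,s,\kappa,\theta$ as in Proposition 8. We show that $L\cong\mathfrak s(s,\omega)$ for some $\omega$.

Let $\Lambda^\circ$ be the set of $\lambda$ for which $\theta(\lambda)$ has infinite order. Its complement is a subgroup of infinite index. Call a subset of $\Lambda$ *thin* if it is contained in finitely many cosets of subgroups of infinite index. The lattice $\Lambda$ is not thin.

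**Step 1: the form $\omega$.** Let $\lambda\in\Lambda^\circ$. By (11), $L_{j\lambda}\ne0$ for all $j\ne0$. So (A) fails on the line through $\lambda$, since it would give $L_{j\lambda}\cong L_0=0$ for some $j\neq0$. Proposition 8 for this line gives $\dim L_\lambda=1$ and
$$a(j\lambda,\mu)=\kappa_\lambda|s_\lambda(j\theta_\lambda(\mu))|,$$
where $\theta_\lambda$ is a homomorphism with $\theta_\lambda(\lambda)=0$.

Take $\mu=\nu_0$ and compare with $a(\nu_0,j\lambda)=\kappa|s(j\theta(\lambda))|$ for all $j$. This gives $s_\lambda=s$, $\kappa_\lambda=\kappa$ and $\theta_\lambda(\nu_0)=\pm\theta(\lambda)$. (If $s=\mathrm{id}$, we first rescale $\theta_\lambda$ so that $\kappa_\lambda=\kappa$.) Fix the sign of $\theta_\lambda$ by requiring $\theta_\lambda(\nu_0)=-\theta(\lambda)$.

The symmetry of $a$ gives $\theta_\lambda(\mu)=\pm\theta_\mu(\lambda)$ for $\lambda,\mu\in\Lambda^\circ$. So if $\lambda,\lambda',\lambda+\lambda',\mu\in\Lambda^\circ$, then
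$$\theta_{\lambda+\lambda'}(\mu)=\eta\,\theta_\lambda(\mu)+\eta'\,\theta_{\lambda'}(\mu)$$
for some signs $\eta,\eta'$. Apply this to the points $\mu+j\nu_0\in\Lambda^\circ$. The same signs occur for two values of $j$. For these signs, $(1-\eta)\theta(\lambda)+(1-\eta')\theta(\lambda')$ has finite order, which forces $\eta=\eta'=1$. Thus $\theta_{\lambda+\lambda'}-\theta_\lambda-\theta_{\lambda'}$ vanishes at some $\mu+j\nu_0$. It also vanishes at $\nu_0$, hence at $\mu$. Since $\Lambda^\circ$ generates $\Lambda$,
$$\theta_{\lambda+\lambda'}=\theta_\lambda+\theta_{\lambda'}\qquad(\lambda,\lambda',\lambda+\lambda'\in\Lambda^\circ).$$

For arbitrary $\mu$, put $\theta_\mu=\theta_{\mu+\lambda}-\theta_\lambda$, where $\lambda,\mu+\lambda\in\Lambda^\circ$. Two choices of $\lambda$ whose difference lies in $\Lambda^\circ$ give the same result, and any two choices can be compared with a third. So this is well defined, and $(\lambda,\mu)\mapsto\theta_\lambda(\mu)$ is biadditive.

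Choose a surjection $\Lambda\to\mathbb Z$ that vanishes off $\Lambda^\circ$, and a basis $(b_i)$ of $\Lambda$ on which it equals $1$. All $b_i$ and $b_i+b_j$ lie in $\Lambda^\circ$, where $\theta_\lambda(\lambda)=0$. So the biadditive map is alternating, and it lifts to a real alternating form $\omega$.

Put $S(\lambda,\mu)=s(\omega(\lambda,\mu))$. For $\lambda\in\Lambda^\circ$, the zero set of $S(\lambda,\cdot)$ is thin. Choose $x_\lambda\in L_\lambda$ of norm $1/\kappa$ for each $\lambda\in\Lambda^\circ$. Then
$$[x_\lambda,x_\mu]=\rho(\lambda,\mu)S(\lambda,\mu)\,x_{\lambda+\mu}\qquad(\lambda,\mu,\lambda+\mu\in\Lambda^\circ),$$
with $|\rho|=1$. We set $\rho=1$ where $S=0$.

**Step 2: removing the phases.** Let $\mathcal V\ne0$ be the space of formal sums $\sum_\mu c_\mu\delta_\mu$ modulo those with thin support. For $\lambda\in\Lambda^\circ$, define an invertible operator on $\mathcal V$ by $T_\lambda\delta_\mu=\rho(\lambda,\mu)\delta_{\lambda+\mu}$.

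Let $\lambda,\lambda',\lambda+\lambda'\in\Lambda^\circ$. For $\mu$ outside a thin set, the Jacobi identity for $x_\lambda,x_{\lambda'},x_\mu$ reads $X_1S_1-X_2S_2=X_3S_3$, where
$$X_1=\rho(\lambda,\lambda'+\mu)\rho(\lambda',\mu),\quad X_2=\rho(\lambda',\lambda+\mu)\rho(\lambda,\mu),\quad X_3=\rho(\lambda,\lambda')\rho(\lambda+\lambda',\mu).$$
The $S_i$ are the same products with $S$ in place of $\rho$. They are real, $S_1S_2\ne0$, and $S_1-S_2=S_3$ by the Jacobi identity in $\mathfrak s(s,\omega)$. So $|X_1S_1-X_2S_2|=|S_1-S_2|$, which forces $X_1=X_2$. If $S_3\neq0$, then also $X_3=X_1$.

Thus $T_\lambda$ and $T_{\lambda'}$ commute, and
$$T_\lambda T_{\lambda'}=\rho(\lambda,\lambda')\,T_{\lambda+\lambda'}\qquad\text{if }S(\lambda,\lambda')\ne0.\tag{12}$$
They also commute when $\lambda+\lambda'\notin\Lambda^\circ$. Indeed, for $\mu$ outside a thin set, $T_{\lambda'}$ is a multiple of $T_\mu T_{\lambda'-\mu}$, and both factors commute with $T_\lambda$.

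So the $T_\lambda$ and the scalars $U(1)$ generate an abelian group. As $U(1)$ is divisible, this group has a character $\chi$ that is the identity on $U(1)$. Replace $x_\lambda$ by $x_\lambda/\chi(T_\lambda)$. By (12),
$$[x_\lambda,x_\mu]=S(\lambda,\mu)\,x_{\lambda+\mu}\qquad(\lambda,\mu,\lambda+\mu\in\Lambda^\circ).\tag{13}$$

**Step 3: the isomorphism.** Let $\mathfrak s=\mathfrak s(s,\omega)$, and let $D\subset L\oplus\mathfrak s$ be the subalgebra generated by the pairs $(x_\lambda,e_\lambda)$ with $\lambda\in\Lambda^\circ$. The complement of $\Lambda^\circ$ is a subgroup, so the projections of $D$ are nonzero graded ideals. They are therefore $L$ and $\mathfrak s$.

If $(x,0)\in D$ is homogeneous, then by (13), $x$ kills $L_\mu$ for all $\mu$ outside a thin set. The homogeneous elements with this property span a graded ideal of $L$ that contains no $x_\lambda$. So $x=0$. The same argument applies to elements $(0,x)\in D$. Hence $D$ is the graph of a graded isomorphism $L\cong\mathfrak s(s,\omega)$. The Theorem is proved. ∎

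## 7. Proofs of the corollaries

**Corollary A.** The Hermitian orthogonal complement of a graded ideal is a graded ideal. So $L$ is a direct sum of minimal graded ideals. Such an ideal $I$ is either central or graded-simple. In the second case $[I^*,I]\ne0$ by adjointness, so $I^*=I$. Thus $I$ is unitary, and the Theorem applies to it.

**Corollary B.** In types 1, 2 and 3, the multiplicities are at most $\dim\mathfrak g$, $N^2$ and $1$ respectively. In type 2 we have $L_0\ne0$.

**Corollary C.** In type 1, $\operatorname{ad}y\operatorname{ad}x$ is induced by an operator on $\mathfrak g$, so it has finitely many eigenvalues. Conversely, assume that $L$ is unitary and satisfies the eigenvalue condition. In type 2, formula (1) shows that all $q_{ij}$ are roots of unity. In type 3, the eigenvalues of $\operatorname{ad}e_{-\lambda}\operatorname{ad}e_\lambda$ are the numbers $-s(\omega(\lambda,\mu))^2$, so $s=\sin$ and $\omega$ takes values in $\pi\mathbb Q$. In both cases the centroid has support of finite index in the underlying lattice of the torus, so $L$ is fgc and (F1) applies. ∎
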